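# The Neukirch–Uchida theorem for maximal pro-ℓ Galois groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ℓ be a prime. We prove the Neukirch–Uchida theorem for all Galois extensions of number fields that contain $\mu_\ell$ and have no cyclic extension of degree ℓ. For these extensions, this removes the abundance hypothesis from a theorem of Karshon and Shusterman. In particular, every number field is determined by the maximal pro-2 quotient of its absolute Galois group, and even by the maximal 3-step solvable pro-2 quotient. We also show that it is determined by its maximal tamely ramified metabelian Galois group.

## 1. Introduction

Algebraic extensions $F$ of $\mathbb Q$ are taken inside a fixed $\overline{\mathbb Q}$, and $G_F=\mathrm{Gal}(\overline{\mathbb Q}/F)$. Homomorphisms of profinite groups are continuous. A field isomorphism $\sigma$ *induces* an isomorphism $\alpha$ of Galois groups if $\alpha(g)=\sigma g\sigma^{-1}$ for all $g$.

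### Previous results

The Neukirch–Uchida theorem says that every isomorphism between absolute Galois groups of number fields is induced by a unique field isomorphism. The following variants are known.

- Uchida [Uc] proved it for solvably closed extensions. The preprint [OAI] extends this to open homomorphisms.
- Saïdi and Tamagawa [ST] showed that the 3-step solvable quotient of $G_K$ determines $K$. They also showed that an isomorphism of $(m+3)$-step solvable quotients is induced by a field isomorphism on the $m$-step quotients.
- Shimizu [Sh] treated maximal pro-$\mathcal C$ quotients when the set of primes occurring in $\mathcal C$ is large (positive upper density suffices). He obtained partial results in the pro-ℓ case.
- Karshon and Shusterman [KS, Theorem 9.4] proved it for extensions $\Omega$ that are *ℓ-sealed* and *abundant*. The first condition means that $\mu_\ell\subset\Omega$ and that, for some finite set $S$ of rational places, $\Omega$ has no cyclic extension of degree ℓ split at all places above $S$. The second means that, for a density one set of primes $p$, the localizations of $\Omega$ above $p$ contain $\mathbb Q_p^{\rm tame}$ or the $\mathbb Z_p^2$-extension of $\mathbb Q_p$. Their applications are the maximal pro-ℓ extension of $K(\mu_\infty)$ and the maximal tame extension of $K$. They propose the prosupersolvable quotient as a further problem.

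In the negative direction, neither the abelian quotient [On] nor the two-step nilpotent quotient [KP] determines $K$.

Abundance makes the residue characteristic of a place visible in its decomposition group. In a pro-ℓ Galois group, a decomposition group away from ℓ does not determine the residue characteristic. We overcome this by a global argument.

### New results

Call $\Omega$ **ℓ-closed** if $\mu_\ell\subset\Omega$ and $\Omega$ has no cyclic extension of degree ℓ. This means ℓ-sealed with $S=\emptyset$.

**Theorem A.** *Let $K_1,K_2$ be number fields and let $\Omega_i/K_i$ be Galois extensions with $\Omega_i$ ℓ-closed. Every isomorphism $\mathrm{Gal}(\Omega_1/K_1)\to\mathrm{Gal}(\Omega_2/K_2)$ is induced by a unique field isomorphism $\Omega_1\to\Omega_2$ carrying $K_1$ onto $K_2$.*

This contains Uchida's theorem and the pro-ℓ-by-cyclotomic theorem [KS, Theorem 1.2]. It also applies to the maximal pro-ℓ extension of $K(\mu_\ell)$, which is not abundant. For $\ell=2$, that is the maximal pro-2 extension of an arbitrary number field.

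Write $K^{(m)}$ for the maximal pro-ℓ extension of $K$ whose Galois group has derived length at most $m$.

**Theorem B.** *Let $K_1,K_2$ be number fields containing $\mu_\ell$, and let $m\ge1$. For every isomorphism $\mathrm{Gal}(K_1^{(m+2)}/K_1)\to\mathrm{Gal}(K_2^{(m+2)}/K_2)$, the resulting isomorphism $\mathrm{Gal}(K_1^{(m)}/K_1)\to\mathrm{Gal}(K_2^{(m)}/K_2)$ is induced by a field isomorphism $K_1^{(m)}\to K_2^{(m)}$ carrying $K_1$ onto $K_2$.*

**Corollary C.** *A number field $K$ is determined up to isomorphism by the maximal 3-step solvable pro-2 quotient of $G_K$. Hence it is determined by each of the maximal pro-2, pronilpotent and prosupersolvable quotients.*

This sharpens the 3-step theorem of [ST], and it answers the prosupersolvable question of [KS] at the level of isomorphism types. It contradicts the assertion, quoted in [KS] from the preprint [GM], that the pronilpotent quotient does not determine $K$. We comment on this in §6.

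Our local theory also sharpens the isomorphism-type part of the tame theorem [KS, Theorem 1.3]. Tameness imposes no condition at infinite places.

**Theorem D.** *A number field $K$ is determined up to isomorphism by the Galois group of its maximal tamely ramified metabelian extension. It is also determined by the maximal metabelian quotient of $G_K$.*

To my knowledge, Theorems A and B, Corollary C and the first assertion of Theorem D are new. I could not consult the work in progress of Pop and Topaz mentioned in [KS], or a 2026 work of Tachihara and Tsujimura on solvable variants cited in arXiv:2612.06709. In particular, I claim no priority for the second assertion of Theorem D.

### Method

We first recover abelianized decomposition groups from cup products. This is in the spirit of the recovery of places from Witt rings in [PSCL]. It determines each Frobenius element only up to an unknown ℓ-adic exponent.

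The main new step uses an infinite family of ℓ-adic characters of CM fields whose local components above ℓ agree up to roots of unity. A transcendence theorem then confines the unknown exponents to a single finite-dimensional $\mathbb Q$-vector space. A second application of the same theorem produces the field isomorphism.

Transcendence methods were applied to Frobenius elements in $\mathbb Z_\ell$-extensions by Emsalem [Em]. The preprint [OAI] uses them in anabelian geometry, and it also concludes by using the faithful Galois action on additive characters. It matches residue characteristics by varying ℓ, which is not possible here.

## 2. Recovering abelianized decomposition groups

In this section, $S$ is either empty or the set of places above ℓ of whichever field is under discussion. Let $L\supset\mu_\ell$ be a number field, let $\Omega/L$ be Galois, and let $A/L$ be its maximal abelian subextension.

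Call $\Omega/L$ **$S$-admissible** if the following holds for every finite $L'/L$ inside $A$: a cyclic extension of $L'$ of degree ℓ lies in $\Omega$ if and only if it is unramified at $S$. For example, $L^{(2)}/L$ is $\emptyset$-admissible.

**Proposition 2.1.** *Let $\Omega_1/L_1$ and $\Omega_2/L_2$ be $S$-admissible, and let $\alpha$ be an isomorphism of their Galois groups. There is a bijection $\varphi$ between the finite places outside $S$ of $L_1$ and those of $L_2$ such that:*

1. *$v\mid\ell$ if and only if $\varphi(v)\mid\ell$;*
2. *the isomorphism $\mathrm{Gal}(A_1/L_1)\to\mathrm{Gal}(A_2/L_2)$ given by $\alpha$ maps the decomposition group of $v$ onto that of $\varphi(v)$.*

*Proof.* We reconstruct these data from the group $\mathrm{Gal}(\Omega/L)$ of an $S$-admissible extension. Throughout, $L'$ is a finite extension of $L$ inside $A$.

Fix an isomorphism $\mu_\ell\cong\mathbb F_\ell$. For $F\supset L$, write $H^1(F)=H^1(G_F,\mathbb F_\ell)\cong F^\times/F^{\times\ell}$. For $a,b\in H^1(L')$, let $(a,b)_w\in\mathbb F_\ell$ be the invariant of $a\cup b$ at a place $w$. We use the following facts from class field theory.

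- The local pairing on $H^1(L'_w)$ is perfect. Up to a fixed sign, $(a,b)_w$ is the value of the character $a_w$ on the local Artin symbol of $b$.
- We have $\sum_w(a,b)_w=0$.
- A class in $H^2(G_{L'},\mathbb F_\ell)$ is determined by its local invariants.

Put $V(L')=H^1(\mathrm{Gal}(\Omega/L'),\mathbb F_\ell)$. By admissibility, this is the subgroup of $H^1(L')$ consisting of classes unramified at $S$. By weak approximation, $H^1(L')\to\bigoplus_{w\in T}H^1(L'_w)$ is surjective for every finite set $T$ of places. Consequently,

$$V(L')\to\bigoplus_{w\in T}H^1(L'_w)\ \text{ is surjective if } T \text{ is finite and disjoint from } S.\tag{2.1}$$

**Step 1: cup products.** Let $a_j\in V(L)$ and $b_j\in V(L')$. We show that if $\sum_j a_j\cup b_j$ vanishes in $H^2(G_{L'},\mathbb F_\ell)$, then it vanishes in $H^2(\mathrm{Gal}(\Omega/L'),\mathbb F_\ell)$.

Choose a continuous function $t:G_{L'}\to\mathbb F_\ell$ with

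$$t(xy)=t(x)+t(y)+\sum_j a_j(x)b_j(y).\tag{2.2}$$

For each place $w\in S$ of $L'$, choose a decomposition group $D_w\subset G_{L'}$, with inertia group $I_w$. The $a_j$ and $b_j$ are unramified at $w$, and $H^2(\widehat{\mathbb Z},\mathbb F_\ell)=0$. So (2.2) has a solution $t_w$ on $D_w$ that factors through $D_w/I_w$. The difference $t|_{D_w}-t_w$ is a character. After subtracting a global character from $t$, we may therefore assume $t|_{D_w}=t_w$ for all $w\in S$.

Now $t$ vanishes on each $I_w$. It vanishes on their conjugates too, because (2.2) gives $t(gxg^{-1})=t(x)$ whenever all $a_j$ and $b_j$ vanish at $x$.

Let $L''\subset A$ be the compositum of $L'$ with the fields cut out by the $a_j$. Then $t|_{G_{L''}}$ is a character unramified at $S$, so it vanishes on $G_\Omega$ by admissibility. By (2.2), $t$ factors through $\mathrm{Gal}(\Omega/L')$, as required.

Let $\mathcal B(L')$ be the space of bilinear forms on $V(L)\times V(L')$ obtained by composing the cup product with a linear functional on $H^2(\mathrm{Gal}(\Omega/L'),\mathbb F_\ell)$. This definition is group-theoretic. By what we have just proved, $\mathcal B(L')$ consists exactly of the forms

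$$B_f(a,b)=\sum_w f_w\,(a,b)_w ,$$

where $f=(f_w)$ is an arbitrary family in $\mathbb F_\ell$. The symbols vanish at complex places and at places in $S$. So we index $f$ by the remaining places, which we call *relevant*.

**Step 2: radicals.** For a relevant place $v$ of $L$, let $R_v=\ker(V(L)\to H^1(L_v))$. By (2.1), these subspaces are nonzero and pairwise incomparable.

*Claim.* Suppose that $\ell\nmid[L':L]$ and that the left radical $R\subset V(L)$ of $B_f$ is nonzero. Then there is $c\in\mathbb F_\ell$ such that

$$R=\bigcap_{v\in T}R_v,\qquad T=\{v: f_w\neq c\text{ for some }w\mid v\}.\tag{2.3}$$

Take $0\ne a\in R$. Its restriction to $L'$ is nonzero. The local characters $f_wa_w$, with trivial components at the other places, define a continuous character of the idèles of $L'$. This character kills every $b\in L'^\times$ that is a local ℓ-th power at $S$, because such a $b$ gives a class in $V(L')$.

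Its restriction to $L'^\times$ therefore factors through the quotient $\prod_{w\in S}L_w'^\times/L_w'^{\times\ell}$. By changing its components at $S$, we obtain an idèle class character. Thus there is $a'\in H^1(L')$ with $a'_w=f_wa_w$ at every relevant $w$.

In particular, $a_w=0$ implies $a'_w=0$ for almost all $w$. By Chebotarev's theorem, $a'=ca$ for some $c\in\mathbb F_\ell$. Hence $f_w=c$ whenever $a_w\ne0$. Any two nonzero classes are both locally nonzero at infinitely many places, again by Chebotarev's theorem. So $c$ does not depend on $a$.

The local degrees of $L'/L$ are prime to ℓ, so $a_v\neq0$ implies $a_w\ne0$ for all $w\mid v$. This proves $R\subset\bigcap_{v\in T}R_v$. Reciprocity gives $B_f=B_{f-c}$, which proves the reverse inclusion and the claim.

**Step 3: places.** Take $L'=L$. By the claim, the left radical of any nonzero form in $\mathcal B(L)$ lies in some $R_v$. Moreover, $R_v$ is the left radical of $(\ ,\ )_v$. So the $R_v$ are exactly the maximal members among the left radicals of nonzero forms in $\mathcal B(L)$. This recovers the relevant places.

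The codimension of $R_v$ is $\dim H^1(L_v)$. It is $1$ for real $v$, it is $2$ for finite $v\nmid\ell$, and it is at least $3$ for $v\mid\ell$. We obtain $\varphi$ and assertion 1.

**Step 4: splitting.** Let $v\notin S$ be finite. For assertion 2, it suffices to decide group-theoretically whether $v$ splits completely in a given $L'$. Since $L'/L$ is abelian, we may assume that its degree is either a power of ℓ or prime to ℓ.

Suppose the degree is a power of ℓ, and let $D\subset\mathrm{Gal}(L'/L)$ be the decomposition group of $v$. Corestriction corresponds to the norm under Kummer theory. So (2.1) and local class field theory give

$$V(L)/(R_v+\mathrm{cor}\,V(L'))\cong D/D^\ell .$$

This group vanishes exactly when $v$ splits completely.

Suppose the degree is prime to ℓ. By (2.3) and incomparability, the forms in $\mathcal B(L')$ whose left radical contains $R_v$ are the linear combinations of the $(\ ,\ )_w$ with $w\mid v$. These forms are linearly independent by (2.1). Hence $v$ splits completely exactly when this space has dimension $[L':L]$. ∎

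## 3. Logarithms and additive characters

### 3.1. The transcendence input

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Let $U\subset\overline{\mathbb Q}^\times$ be the group of elements that are units at all places above ℓ. The kernel of the ℓ-adic logarithm on $U$ is the group of roots of unity. So $\log$ identifies $U\otimes\mathbb Q$ with a $\mathbb Q$-subspace $\mathcal L\subset\overline{\mathbb Q}_\ell$.

We use the ℓ-adic Waldschmidt–Masser theorem [Wa, Ma]. It is stated in the following form in [Da, Theorem 1.6], and the ℓ-adic case is proved in [Da, §5].

**Theorem 3.1 (Waldschmidt–Masser).** *Let $M$ be an $r\times n$ matrix with entries in $\mathcal L$ and rank less than $rn/(r+n)$. There are $P\in\mathrm{GL}_r(\mathbb Q)$ and $Q\in\mathrm{GL}_n(\mathbb Q)$ such that $PMQ$ has an $r'\times n'$ block of zeros with $r'/r+n'/n>1$.*

Define

$$\mathrm{Log}:U\otimes_{\mathbb Z}\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_\ell,\qquad x\otimes c\mapsto c\log x .$$

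For a $\mathbb Q$-subspace $C\subset\overline{\mathbb Q}_\ell$, let $N(C)$ be the kernel of $\mathrm{Log}$ on $U\otimes C$. The following consequence of Theorem 3.1 is well known (compare [Em]).

**Lemma 3.2.** *If $\dim_{\mathbb Q}C=r<\infty$, then $\dim_{\mathbb Q}N(C)\le r(r-1)$.*

*Proof.* We use induction on $r$. The cases $r\le1$ are clear. A basis $c=(c_1,\dots,c_r)$ of $C$ identifies $U\otimes C$ with $\mathcal L^r$.

Suppose $N(C)$ contains $n>r(r-1)$ independent elements. They are the columns of a matrix $M$ with $cM=0$. Thus $\operatorname{rank}M\le r-1<rn/(r+n)$.

Apply Theorem 3.1, noting that $r',n'\geq 1$. Replace $c$ by $cP^{-1}$ and $M$ by $PMQ$. We obtain $n'$ independent elements of $N(C')$ for a subspace $C'$ of dimension $s=r-r'<r$. But $n'>ns/r\ge(r-1)s\ge s(s-1)$, which contradicts the induction hypothesis. ∎

For a finite place $y$ of $\overline{\mathbb Q}$ above $p\neq\ell$, let $\mathrm{ord}_y$ be the valuation with $\mathrm{ord}_y(p)=1$. Extend it linearly to a map $U\otimes\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_\ell$. Any given element has nonzero valuations above only finitely many rational primes. So Lemma 3.2 gives:

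**Corollary 3.3.** *If $\dim_{\mathbb Q}C<\infty$, then for all but finitely many primes $p$, every $\mathrm{ord}_y$ with $y\mid p$ vanishes on $N(C)$.*

### 3.2. Additive characters and their weights

For a number field $L$, put

$$X(L)=\mathrm{Hom}(G_L,\mathbb Q_\ell)\otimes_{\mathbb Q_\ell}\overline{\mathbb Q}_\ell .$$

We view its elements as homomorphisms $G_L\to\overline{\mathbb Q}_\ell$. They factor through $\mathrm{Gal}(L^{(1)}/L)$ and are unramified outside ℓ.

Restriction to open subgroups is injective. For any $E\subset\overline{\mathbb Q}$, let $X(E)$ be the union of the $X(L)$ over number fields $L\subset E$, and put $X=X(\overline{\mathbb Q})$. The group $G_{\mathbb Q}$ acts on $X$ by $(g\chi)(x)=\chi(g^{-1}xg)$. We have $gX(E)=X(gE)$, and $X^{G_L}=X(L)$ by inflation–restriction.

Normalize the Artin map so that uniformizers map to arithmetic Frobenius elements. Since class groups are finite, class field theory identifies $X(L)$ with the space of continuous homomorphisms $(\mathcal O_L\otimes\mathbb Z_\ell)^\times\to\overline{\mathbb Q}_\ell$ that vanish on $\mathcal O_L^\times$. The homomorphism attached to $\chi$ can be written uniquely as

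$$x\longmapsto-\sum_{\tau:L\to\overline{\mathbb Q}}\mathrm{wt}_\chi(\tau)\log\tau(x).\tag{3.1}$$

We call the coefficients $\mathrm{wt}_\chi(\tau)\in\overline{\mathbb Q}_\ell$ the **weights** of $\chi$.

Restriction of characters corresponds to the norm on idèles. So $\mathrm{wt}_\chi$ is a locally constant function on $G_{\mathbb Q}$ that does not depend on $L$. It determines $\chi$, and

$$\mathrm{wt}_{g\chi}(\tau)=\mathrm{wt}_\chi(\tau g).\tag{3.2}$$

A character $\chi\in X(L)$ is unramified at a place $w\mid\ell$ exactly when its weights vanish at all embeddings inducing $w$. Let $W(\chi)$ be the $\mathbb Q$-span of the weights of $\chi$. It is finite-dimensional.

**Lemma 3.4.** *If $E$ contains a totally imaginary number field, then the pointwise stabilizer of $X(E)$ in $G_{\mathbb Q}$ is $G_E$.*

*Proof.* Clearly $G_E$ fixes $X(E)$. Conversely, suppose $g$ fixes $X(E)$ pointwise. Let $L\subset E$ be a totally imaginary number field, and let $L'\subset L$ be the fixed field of $\langle G_L,g\rangle$. Then $X(L)=X(L')$. By (3.1) and Dirichlet's unit theorem,

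$$\tfrac12[L:\mathbb Q]<\dim X(L)=\dim X(L')\le[L':\mathbb Q].$$

Hence $L'=L$, so $g\in G_L$. Such fields $L$ exhaust $E$. ∎

Let $v$ be a place of $\overline{\mathbb Q}$ above a prime $p\ne\ell$, and let $\chi\in X(L)$. Let $\mathfrak p$ be the prime of $L$ below $v$, of residue degree $f$ over $p$. Put

$$\chi[v]=\chi(\mathrm{Frob}_{\mathfrak p})/f .$$

This does not depend on $L$. It vanishes exactly when $\chi$ vanishes on the decomposition group of $\mathfrak p$.

Let $\kappa\in X(\mathbb Q)$ be the logarithm of the ℓ-adic cyclotomic character. Then $\mathrm{wt}_\kappa=1$ and $\kappa[v]=\log p\ne0$.

**Lemma 3.5.** *Let $M/\mathbb Q$ be finite Galois, let $\chi\in X(M)$, and let $v$ be a place of $\overline{\mathbb Q}$ above a prime $p\neq\ell$. There is $z\in U\otimes W(\chi)$ such that:*

1. *$\mathrm{Log}\,z=\chi[v]$;*
2. *$\mathrm{ord}_y z=0$ for all $y\nmid p$;*
3. *if $p$ splits completely in $M$, then $\mathrm{ord}_{\tau v}\,z=\mathrm{wt}_\chi(\tau)$ for all $\tau\in G_{\mathbb Q}$.*

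*Proof.* Let $\mathfrak p$ be the prime of $M$ below $v$, of residue degree $f$. Write $\mathfrak p^h=(x)$ with $h\ge1$, and put

$$z=\sum_{\rho\in\mathrm{Gal}(M/\mathbb Q)}\rho(x)\otimes\frac{\mathrm{wt}_\chi(\rho)}{hf}.$$

The character $\chi$ kills the principal idèle $x$. So (3.1) gives $h\chi(\mathrm{Frob}_{\mathfrak p})=\sum_\rho\mathrm{wt}_\chi(\rho)\log\rho(x)$, which is assertion 1. Assertion 2 is clear. If $p$ splits completely, then $f=1$, and $\mathrm{ord}_{\tau v}\,\rho(x)$ equals $h$ for $\rho=\tau|_M$ and $0$ otherwise. This gives assertion 3. ∎

### 3.3. A family of characters with fixed behaviour above ℓ

Let $\eta:G_{\mathbb Q}\to\overline{\mathbb Q}^\times$ be an odd character of finite order. Let $F$ be the imaginary abelian field that it cuts out, with complex conjugation $c$. For a unit $e$ of $F$, the quotient $c(e)/e$ is a root of unity. Since $\eta(\tau c)=-\eta(\tau)$, we get $\sum_\tau\eta(\tau)\log\tau(e)=0$. Hence there is $\chi_\eta\in X(F)$ with

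$$\mathrm{wt}_{\chi_\eta}=\eta .$$

By (3.2), $g\chi_\eta=\eta(g)\chi_\eta$ for all $g\in G_{\mathbb Q}$.

Fix a faithful character $\omega$ of the cyclic group $\mathrm{Gal}(\mathbb Q(\mu_{2\ell})/\mathbb Q)$. It is odd and ramified at ℓ.

Let $\mathcal E$ be the group of characters $\varepsilon:G_{\mathbb Q}\to\mu_\ell$ that are locally trivial at ℓ and at $\infty$. For $\varepsilon\in\mathcal E$, the character $\omega\varepsilon$ is odd.

The group $\mathrm{Hom}(G_{\mathbb Q},\mu_\ell)$ is infinite, and local triviality at a given place defines a subgroup of finite index. So for any prime $p$, infinitely many $\varepsilon\in\mathcal E$ are locally trivial at $p$.

**Lemma 3.6.** *Let $\varepsilon\in\mathcal E$, let $L$ be a number field with $\chi_\omega,\chi_{\omega\varepsilon}\in X(L)$, and let $w\mid\ell$ be a place of $L$. There is $\zeta\in\mu_\ell$ such that $\chi_{\omega\varepsilon}-\zeta\chi_\omega$ vanishes on the whole decomposition group of $w$.*

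*Proof.* Choose $\tau\in G_{\mathbb Q}$ inducing $w$. Let $I\subset D\subset G_{\mathbb Q}$ be the inertia and decomposition groups of the place of $\overline{\mathbb Q}$ induced by $\tau$. Put $\zeta=\varepsilon(\tau)$ and $\psi=\chi_{\omega\varepsilon}-\zeta\chi_\omega$. Since $\varepsilon|_D=1$, we have

$$\mathrm{wt}_\psi(\tau d)=0\quad\text{and}\quad d\psi=\omega(d)\psi\qquad(d\in D).$$

Let $M\supset L$ be finite Galois over $\mathbb Q$. The first identity shows that $\psi$ vanishes on $I\cap G_M$.

Let $d\in D$ and $x\in D\cap G_M$. As $D/I$ is abelian, the commutator of $d$ and $x$ lies in $I\cap G_M$. Therefore

$$\omega(d)\psi(x)=\psi(d^{-1}xd)=\psi(x).$$

Choosing $d$ with $\omega(d)\ne1$ gives $\psi(x)=0$. So $\psi$ vanishes on an open subgroup of $D\cap G_L$. Its target is torsion-free, so it vanishes on $D\cap G_L$. ∎

## 4. Proof of Theorems A and B and Corollary C

Let $\mathbb Q^{[\ell]}$ be the compositum of $\mathbb Q(\mu_{2\ell})$ and all cyclic extensions of $\mathbb Q$ of degree ℓ. All the characters $\chi_{\omega\varepsilon}$ lie in $X(\mathbb Q^{[\ell]})$.

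**Theorem 4.1.** *For $i=1,2$, let $K_i\subset E_i\subset\Omega_i$, where $K_i$ is a number field and $E_i,\Omega_i$ are Galois over $K_i$. Assume that*

- *$E_i\supset\mathbb Q^{[\ell]}$;*
- *$\Omega_i\supset L^{(2)}$ for every number field $L$ with $K_i\subset L\subset E_i$.*

*Let $\alpha:\mathrm{Gal}(\Omega_1/K_1)\to\mathrm{Gal}(\Omega_2/K_2)$ be an isomorphism mapping $\mathrm{Gal}(\Omega_1/E_1)$ onto $\mathrm{Gal}(\Omega_2/E_2)$. Then the resulting isomorphism $\bar\alpha:\mathrm{Gal}(E_1/K_1)\to\mathrm{Gal}(E_2/K_2)$ is induced by a field isomorphism $E_1\to E_2$ carrying $K_1$ onto $K_2$.*

*Proof.* By a *pair* we mean number fields $L_1,L_2$ with $K_i(\mu_\ell)\subset L_i\subset E_i$ and $\alpha(\mathrm{Gal}(\Omega_1/L_1))=\mathrm{Gal}(\Omega_2/L_2)$. The pairs form a directed system exhausting $E_1$ and $E_2$.

Every character in $X(L_i)$ factors through $\mathrm{Gal}(\Omega_i/L_i)$. So $\chi\mapsto\chi\circ\alpha^{-1}$ defines a $\overline{\mathbb Q}_\ell$-linear isomorphism $\theta:X(E_1)\to X(E_2)$. It maps $X(L_1)$ onto $X(L_2)$ for each pair, and

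$$\theta(x\chi)=\bar\alpha(x)\,\theta\chi\qquad(x\in\mathrm{Gal}(E_1/K_1)).\tag{4.1}$$

For each pair, $\mathrm{Gal}(L_i^{(2)}/L_i)$ is the maximal metabelian pro-ℓ quotient of $\mathrm{Gal}(\Omega_i/L_i)$. So $\alpha$ induces an isomorphism between these two quotients. Proposition 2.1, with $S=\emptyset$, gives a bijection $\varphi$ between the finite places of $L_1$ and those of $L_2$. It preserves the places above ℓ, and for $\chi\in X(L_1)$,

$$\chi\text{ vanishes on }D_w\iff\theta\chi\text{ vanishes on }D_{\varphi(w)},\tag{4.2}$$

where $D_w$ denotes the decomposition group. We will not need any compatibility between the bijections for different pairs.

Let $k$ be the number field generated by $\mu_\ell$ and the values of $\omega$. Let $C\subset\overline{\mathbb Q}_\ell$ be the $k$-span of the weights of the single character $\theta\chi_\omega$. It is finite-dimensional over $\mathbb Q$.

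**Step 1.** *We have $W(\theta\chi_{\omega\varepsilon})\subset C$ for every $\varepsilon\in\mathcal E$.*

Choose a pair with $\chi_\omega,\chi_{\omega\varepsilon}\in X(L_1)$. Any $\tau\in G_{\mathbb Q}$ induces a place of $L_2$ above ℓ, which is $\varphi(w)$ for some $w\mid\ell$. By Lemma 3.6 and (4.2), there is $\zeta\in\mu_\ell$ such that $\theta\chi_{\omega\varepsilon}-\zeta\,\theta\chi_\omega$ vanishes on $D_{\varphi(w)}$. Its weight at $\tau$ is therefore zero. Thus

$$\mathrm{wt}_{\theta\chi_{\omega\varepsilon}}(\tau)=\zeta\,\mathrm{wt}_{\theta\chi_\omega}(\tau)\in C .$$

**Step 2.** *Let $Y\subset X(E_1)$ be a finite-dimensional subspace, and let $v$ be a place of $\overline{\mathbb Q}$ above a prime $p\equiv1\pmod{2\ell}$. There are a finite place $v'\nmid\ell$ of $\overline{\mathbb Q}$ and a nonzero element $u\in C$ such that*

$$(\theta\chi)[v']=u\,\chi[v]\qquad(\chi\in Y).\tag{4.3}$$

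Put $r=\dim_{\mathbb Q}C+[k:\mathbb Q]$. Choose $n>r(r-1)$ distinct characters $\varepsilon_1,\dots,\varepsilon_n\in\mathcal E$ that are locally trivial at $p$, and put $\eta_j=\omega\varepsilon_j$. Then $p$ splits completely in the field cut out by $\eta_j$.

Choose a pair such that $X(L_1)$ contains $Y$ and all the $\chi_{\eta_j}$. Let $v'$ be a place of $\overline{\mathbb Q}$ above $\varphi(v|_{L_1})$.

By (4.2), the linear functionals $\chi\mapsto\chi[v]$ and $\chi\mapsto(\theta\chi)[v']$ on $X(L_1)$ have the same kernel. They are nonzero, since $\kappa[v]\neq0$. So (4.3) holds on all of $X(L_1)$ for some $u\in\overline{\mathbb Q}_\ell^\times$.

Suppose $u\notin C$. Since $C$ is a $k$-vector space, $C\cap uk=0$. By Lemma 3.5 and Step 1, there are $z_j\in U\otimes k$ and $z_j'\in U\otimes C$ with

$$\mathrm{Log}\,z_j=\chi_{\eta_j}[v],\qquad \mathrm{ord}_{\tau v}\,z_j=\eta_j(\tau)\ \ (\tau\in G_{\mathbb Q}),\qquad \mathrm{Log}\,z'_j=(\theta\chi_{\eta_j})[v'].$$

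The elements $z_j'-uz_j$ therefore lie in $N(C\oplus uk)$.

Distinct characters are linearly independent, so the valuations show that the $z_j$ are linearly independent over $\mathbb Q$. Projecting to $U\otimes uk$, we see that the $z_j'-uz_j$ are also linearly independent. Hence $\dim_{\mathbb Q}N(C\oplus uk)\ge n>r(r-1)$. This contradicts Lemma 3.2, so $u\in C$.

**Step 3.** *Let $Y\subset X(E_1)$ be a finite-dimensional subspace containing $\kappa$. There are $u\in\overline{\mathbb Q}_\ell^\times$ and $g\in G_{\mathbb Q}$ such that $\theta\chi=u\cdot g\chi$ for all $\chi\in Y$.*

Choose a basis $\chi_1=\kappa,\chi_2,\dots,\chi_d$ of $Y$. Let $C'$ be the $\mathbb Q$-span of all the spaces $W(\theta\chi_j)$ and all the products $C\cdot W(\chi_j)$. It is finite-dimensional. Choose a finite Galois extension $M/\mathbb Q$ containing $\mu_{2\ell}$ such that $X(M)$ contains $Y$ and $\theta Y$.

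By Corollary 3.3, there is a prime $p\neq\ell$, split completely in $M$, such that every $\mathrm{ord}_y$ with $y\mid p$ vanishes on $N(C')$. Choose a place $v\mid p$, and take $v'$ and $u\in C$ from Step 2.

Apply Lemma 3.5 over $M$ to $(\chi_j,v)$ and to $(\theta\chi_j,v')$, obtaining elements $z_j$ and $z'_j$. Since $u\in C$, we have $z'_j-uz_j\in U\otimes C'$. By (4.3), this element lies in $N(C')$. By the choice of $p$,

$$\mathrm{ord}_{\tau v}\,z'_j=u\,\mathrm{ord}_{\tau v}\,z_j=u\,\mathrm{wt}_{\chi_j}(\tau)\qquad(\tau\in G_{\mathbb Q}).\tag{4.4}$$

For $j=1$, the right side is $u\ne0$. So $v'$ lies above $p$, by Lemma 3.5(2). Write $v'=gv$ with $g\in G_{\mathbb Q}$. Lemma 3.5(3), together with (4.4) and (3.2), now gives

$$\mathrm{wt}_{\theta\chi_j}(\tau)=\mathrm{ord}_{\tau gv}\,z'_j=u\,\mathrm{wt}_{\chi_j}(\tau g)=u\,\mathrm{wt}_{g\chi_j}(\tau).$$

Weights determine characters, so $\theta\chi_j=u\cdot g\chi_j$ for all $j$.

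**Step 4: conclusion.** Since $G_{\mathbb Q}$ fixes $\kappa$, the scalar in Step 3 satisfies $\theta\kappa=u\kappa$. So it does not depend on $Y$.

The sets $\{g\in G_{\mathbb Q}:\theta=ug\text{ on }Y\}$ are closed and nonempty, and they decrease as $Y$ grows. By compactness, there is $g\in G_{\mathbb Q}$ with $\theta=ug$ on all of $X(E_1)$.

Then $X(gE_1)=X(E_2)$, so $gE_1=E_2$ by Lemma 3.4. Put $\sigma=g|_{E_1}$. For $x\in\mathrm{Gal}(E_1/K_1)$, equation (4.1) shows that the automorphisms $\bar\alpha(x)$ and $\sigma x\sigma^{-1}$ of $E_2$ act identically on $X(E_2)$. By Lemma 3.4, they are equal. Taking fixed fields gives $\sigma K_1=K_2$. ∎

**Proof of Theorem A.** An ℓ-closed field has no nontrivial pro-ℓ Galois extension. It therefore contains every pro-ℓ Galois extension of each of its subfields. So Theorem 4.1 applies with $E_i=\Omega_i$, which proves existence.

Suppose $\sigma$ and $\sigma'$ both induce the given isomorphism. Then $\sigma^{-1}\sigma'$ is an automorphism of $\Omega_1$ that centralizes $\mathrm{Gal}(\Omega_1/K_1)$. Every element of $X(\Omega_1)$ is a character of an open subgroup of this group. So $\sigma^{-1}\sigma'$ acts trivially on $X(\Omega_1)$, and it is the identity by Lemma 3.4. ∎

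**Proof of Theorem B.** Take $E_i=K_i^{(m)}$ and $\Omega_i=K_i^{(m+2)}$. Since $\mu_\ell\subset K_i$ and $m\ge1$, we have $\mathbb Q^{[\ell]}\subset E_i$. If $L\subset E_i$, then $L^{(2)}E_i/E_i$ is a metabelian pro-ℓ extension, so $L^{(2)}\subset\Omega_i$. Finally, $\mathrm{Gal}(\Omega_i/E_i)$ is the $m$-th closed derived subgroup of $\mathrm{Gal}(\Omega_i/K_i)$, so every isomorphism respects it. Theorem 4.1 applies. ∎

**Proof of Corollary C.** Apply Theorem B with $\ell=2$ and $m=1$. Each of the other three groups has the same maximal 3-step solvable pro-2 quotient as $G_K$. ∎

## 5. Proof of Theorem D

Let $\Omega_1/K_1$ and $\Omega_2/K_2$ be either both the maximal metabelian extensions or both the maximal tame metabelian extensions. Let $\alpha$ be an isomorphism of their Galois groups.

Take $\ell=2$. In the first case, the extensions are $\emptyset$-admissible. In the second, they are $S$-admissible for $S$ the set of places above $2$, because a quadratic extension is tame exactly when it is unramified above $2$. Proposition 2.1 gives a bijection $\varphi$ between the finite places of odd residue characteristic. It matches the decomposition groups $D_v$ in the abelianizations.

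**Residue characteristics.** We use the Grunwald–Wang theorem in the following form [AT, Ch. X, Theorem 5]: local characters of order dividing $n$, given at finitely many places, are the components of a global character of order dividing $2n$.

Thus every finite-order character of $K_v^\times$ is a component of a global character of finite order. If the local character is tame of order $n$, we also prescribe trivial components at the other places dividing $2n$. The global character is then tame everywhere.

It follows that $D_v$ is the profinite completion of $K_v^\times$ in the first case. In the second case, it is the profinite completion of $K_v^\times$ modulo principal units. For $v\mid p$, these groups are respectively

$$\widehat{\mathbb Z}\times\mu(K_v)\times\mathbb Z_p^{[K_v:\mathbb Q_p]}\qquad\text{and}\qquad\widehat{\mathbb Z}\times\mathbb Z/(Nv-1).$$

In the first case, $p$ is the only prime at which $D_v$ modulo torsion has a Sylow subgroup that is not procyclic. In the second, the torsion subgroup determines $Nv$. So $\varphi$ preserves residue characteristics.

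**The field.** We finish with a standard induced-character argument; compare [CdSLMS] and [So].

Let $M/\mathbb Q$ be a finite Galois extension containing $K_1K_2$. Choose an odd prime $p$ split completely in $M$, and a place $v\mid p$ of $K_1$. By weak approximation, there is a character $\psi_1:G_{K_1}\to\{\pm1\}$ that is locally nontrivial at $v$ and locally trivial at all other places above $2p$. It factors through $\mathrm{Gal}(\Omega_1/K_1)$. Put $\psi_2=\psi_1\circ\alpha^{-1}$. For every finite place $y\nmid2$ of $K_1$, the character $\psi_1$ is locally trivial at $y$ exactly when $\psi_2$ is locally trivial at $\varphi(y)$.

Let $q$ be an odd prime that splits completely in $M$ and above which both $\psi_i$ are unramified. The character of $\mathrm{Ind}_{G_{K_i}}^{G_{\mathbb Q}}\psi_i$ takes the value $\sum_{y\mid q}\psi_i(\mathrm{Frob}_y)$ at $\mathrm{Frob}_q$. This value is the same for $i=1$ and $i=2$. By Chebotarev's theorem, the two induced characters agree on $G_M$.

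On $G_M$, the $i$-th induced character is a sum of $G_{\mathbb Q}$-conjugates of $\psi_i|_{G_M}$. Hence $\psi_2|_{G_M}$ is the conjugate of $\psi_1|_{G_M}$ by some $g\in\mathrm{Gal}(M/\mathbb Q)$.

Let $T_i$ be the set of places of $M$ above $p$ at which $\psi_i|_{G_M}$ is locally nontrivial. Then $T_2=gT_1$. Since $p$ splits completely, $T_1$ is the set of places above $v$, and $T_2$ is the set of places above $\varphi(v)$. So $T_i$ is a single orbit of $\mathrm{Gal}(M/K_i)$.

The group $\mathrm{Gal}(M/\mathbb Q)$ acts simply transitively on the places above $p$. The stabilizer of $T_i$ is therefore exactly $\mathrm{Gal}(M/K_i)$. Hence $K_2=gK_1$. ∎

## 6. Remarks

**The conflict with [GM].** Corollary C is incompatible with the negative result on pronilpotent quotients as it is quoted in [KS]. I could not consult the text of [GM]. As I recall it, its examples come from integrally Gassmann equivalent subgroups. The following example shows that such subgroups need not have isomorphic nilpotent quotients.

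By Scott [Sc], the group $G=\mathrm{PSL}_2(\mathbb F_{29})$ has nonconjugate subgroups $H_1,H_2\cong A_5$ with $\mathbb Z[G/H_1]\cong\mathbb Z[G/H_2]$. Let $P$ be a nonabelian group of order $8$. Put $\Gamma=P^{G/H_1}\rtimes G$ and $\Gamma_i=P^{G/H_1}\rtimes H_i$. Then $\mathbb Z[\Gamma/\Gamma_1]\cong\mathbb Z[\Gamma/\Gamma_2]$.

Since $H_1$ fixes a point of $G/H_1$, the group $\Gamma_1$ surjects onto $P$. On the other hand, $H_2$ fixes no point, and being perfect it dies in every nilpotent quotient of $\Gamma_2$. In such a quotient, each factor $P$ has the same image as another factor, with which it commutes. So every nilpotent quotient of $\Gamma_2$ is abelian.

**Cases not covered.** We do not remove abundance for ℓ-sealed extensions with $S\neq\emptyset$, since these need not contain any $\mathbb Z_\ell$-extension. We do not treat the maximal pro-ℓ quotient of $G_K$ when ℓ is odd and $\mu_\ell\not\subset K$. We also do not know whether the metabelian pro-2 quotient determines $K$.
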